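# Arthur points and a logarithmic bound for the rank of Selmer groups

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction. 1. A lower bound for multiplicities. 2. Cup products and auxiliary primes. 3. A patched eigenvariety. 4. The Arthur point and the proof of the theorem.

## Introduction

Since Ribet [Ri], congruences between automorphic forms have served to show that Selmer groups are large. Bellaïche and Chenevier [BC] gave this principle a geometric form. If $V$ has sign $-1$, the representation $1\oplus V\oplus\chi$, where $\chi$ is the cyclotomic character, defines an *Arthur point* of a unitary eigenvariety, and the tangent space at this point bounds the Selmer rank of $V$ from below.

We use the same point in the opposite direction. A Selmer group of large rank forces exponentially many $p$-adic automorphic forms to collide there, whereas only polynomially many are available.

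The Bloch–Kato conjecture indicates what bound to expect. It identifies $\dim H^1_f(\mathbb Q,V)$ with a central order of vanishing, which by Jensen's formula is at most a constant times the logarithm of the analytic conductor (see [Me] for refinements). We prove this bound for the Selmer group itself.

Let $n\equiv2\pmod 4$. Let $\pi$ be a self-dual cuspidal representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$ of symplectic type and conductor $N$. Assume that its infinitesimal character is $\{\pm a_1,\dots,\pm a_{n/2}\}$, with $a_i\in\frac12+\mathbb Z$ and $a_1>\dots>a_{n/2}\geq\frac32$. Let $V$ be a $p$-adic Galois representation attached to $\pi|\det|^{1/2}$. It is pure of weight $-1$ and symplectic with multiplier $\chi$ ([Ca], [BC2]).

**Theorem.** *Assume that $p>n+3$, that $p\nmid N$, and that:*

- *(H1) $V|_{G_{\mathbb Q_p}}$ has a regular non-critical refinement;*
- *(H2) $V$ is absolutely irreducible on $G_{\mathbb Q(\mu_{p^\infty})}$, and some element of this group has $n$ distinct eigenvalues on the residual representation $\bar V$.*

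*Then, for a constant $C_n$ depending only on $n$,*
$$\dim H^1_f(\mathbb Q,V)\ \leq\ C_n\log(a_1Np).$$

Condition (H1) asks for an ordering $\varphi_1,\dots,\varphi_n$ of the crystalline Frobenius eigenvalues with two properties. Each $\varphi_1\cdots\varphi_j$ is a simple eigenvalue on $\Lambda^jD_{\rm crys}(V)$, and the associated flag is in general position with the Hodge filtration. It holds whenever $V$ is ordinary at $p$. For $n=2$ the hypotheses become explicit.

**Corollary.** *Let $f$ be a newform of even weight $k\geq4$ for $\Gamma_0(N)$, and let $p\geq7$ be a prime not dividing $N$. Let $V$ be the self-dual twist of a $p$-adic representation of $f$. Assume that $a_p(f)^2\neq4p^{k-1}$ and that $\bar V^{\rm ss}$ is not scalar on $G_{\mathbb Q(\mu_p)}$. Then*
$$\dim H^1_f(\mathbb Q,V)\leq C\log(kNp)$$
*for an absolute constant $C$.*

The constant does not depend on the coefficient field, and this is the main point. Descent bounds the rank through the class group of the field cut out by $\bar V$, whose degree may a priori be exponential in $kN$. Kato [Ka] bounds the rank by the order of vanishing of a $p$-adic $L$-function, for which we know no estimate of this size. In weight $2$, which we exclude, a rank formula for abelian varieties has recently been announced by OpenAI (as reported in arXiv:2612.48326). We know no counterpart in higher weight.

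Our theorem falls short of the Bloch–Kato conjecture: it does not compare the Selmer rank with the order of vanishing.

The closest earlier work is [BC, §§8–9], whose analysis of the reducibility locus we follow; see also [SU]. The idea that a large rank forces a large Hecke algebra appears, for elliptic curves and $p=2$, in Dummigan's study of Watkins' conjecture [Du]. Patched eigenvarieties are due to Breuil, Hellmann and Schraen [BHS]. The description of Selmer groups by skew matrices goes back to Mazur and Rubin [MR].

Section 1 is pure algebraic geometry. It shows that a local ring whose equations contain a generic alternating system has exponentially large multiplicity. A bounded loss in the dimension count is allowed, so no $R=\mathbb T$ theorem at the Arthur point is needed. Section 2 chooses Taylor–Wiles primes, not to kill obstructions, but to make them generic. Section 3 builds the corresponding eigenvariety and bounds its degree. Section 4 combines these results. The order of dependence is
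$$2\longrightarrow3\longrightarrow4\longleftarrow1.$$

We use the conventions of [BC], in which $\chi$ has Hodge–Tate weight $-1$, and the numbering of its arXiv version. The coefficient field $L/\mathbb Q_p$ is finite and large enough, with integers $\mathcal O$. Implied constants depend only on $n$.

## 1. A lower bound for multiplicities

### 1.1. The kernel variety

Let $H$ and $\eta$ be the two hyperplane classes on $\mathbb P^M\times\mathbb P^{h-1}$. For an irreducible subvariety $Y$, put
$$m_Y(u)=\sum_j\bigl(H^{\dim Y-j}\eta^j\cdot Y\bigr)\,u^{h-1-j}.$$
This polynomial has non-negative coefficients.

Let $\mathcal N\subset\mathbb P^{\binom h2-1}\times\mathbb P^{h-1}$ be the variety of pairs $(d,\beta)$, where $d$ is an alternating $h\times h$ matrix and $d\beta=0$. It is a projective bundle over $\mathbb P^{h-1}$, of dimension $\binom h2-1$.

**Lemma 1.1.1.** *Let $Y\subset\mathcal N$ be irreducible, of codimension $\epsilon\leq3n+2$. For $h$ large enough in terms of $n$, we have $m_Y(3)\gg(7/2)^h$.*

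*Proof —* The vector $d\beta$ is orthogonal to $\beta$. Hence $\mathcal N$ is the zero scheme of a regular section of the bundle $\Omega^1_{\mathbb P^{h-1}}(1)\otimes\mathcal O(H+\eta)$, of rank $h-1$. Its top Chern class gives
$$Q(u):=m_{\mathcal N}(u)=\sum_{i<h}(-u)^i(1+u)^{h-1-i}=\frac{(1+u)^h-(-u)^h}{1+2u}.$$
The coefficient of $u^j$ in $Q$ has absolute value at most $\binom hj$.

By the projective bundle formula, $H$ and $\eta$ generate the integral Chow ring of $\mathcal N$. So $m_Y\equiv PQ\pmod{u^h}$ for a non-zero $P\in\mathbb Z[u]$ of degree at most $\epsilon$. Let $\|P\|\geq1$ be the largest absolute value of its coefficients.

The terms of $PQ$ of degree at least $h$ have coefficients $O(\|P\|h^\epsilon)$. By equivalence of norms on polynomials of bounded degree, some $u\in[5/2,3]$ satisfies $|P(u)|\gg\|P\|$. Then
$$m_Y(3)\geq m_Y(u)\geq|P(u)|\,Q(u)-O(\|P\|h^\epsilon3^h)\gg(7/2)^h.\qquad\square$$

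### 1.2. Local rings

Let $(A,\mathfrak m)$ be a reduced noetherian local $L$-algebra with residue field $L$ and total fraction ring $K$. Let $h\geq0$ and $h'\geq n$. Suppose given:

- elements $b_1,\dots,b_h$, $\ c_1,\dots,c_{h'}$, $\ g_1,g_2$ of $K$;
- elements $d_0$, $\ d_{ij}=-d_{ji}$ $(i,j\leq h)$ and $d'_{ik}$ $(i\leq h'-n,\ k\leq h')$ of $\mathfrak m$, generating an ideal $\mathfrak d$.

Put $s=1+\binom h2+(h'-n)h'$, and
$$B=\sum Ab_j,\qquad C=\sum Ac_k+g_1B+g_2B,\qquad I=BC,\qquad J=I+\mathfrak d^2.$$

**Proposition 1.2.1.** *Assume that:*

1. *$\mathfrak m=I+\mathfrak d$ and $\dim A>s$;*
2. *for $i\leq h-2n$, we have $\sum_j(d_{ij}+w_{ij}d_0)b_j\in JB$, for some $w_{ij}\in L$;*
3. *for $i\leq h'-n$, we have $\sum_kd'_{ik}c_k\in JC+g_1B+g_2B$.*

*Then the Hilbert–Samuel multiplicity satisfies $e(A)\gg(7/6)^h$.*

*Proof —* We may assume that $h$ is large.

*First step: degeneration.* Put $a=h'+2$. The ideal $\mathfrak m$ is generated by the $d$'s (including the $d'_{ik}$), the $u_{jk}=b_jc_k$, and the $v_{jj'l}=b_jb_{j'}g_l$. Give these three families the weights $a$, $a+1$ and $2a+2$. Let $F^r$ be the ideal generated by the monomials of weight at least $r$.

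For a graded algebra $\mathcal G$ of dimension $D$, put
$$e(\mathcal G)=\lim_r D!\,r^{-D}\dim\mathcal G_{<ar}.$$
Since $F^{3ar}\subset\mathfrak m^r\subset F^{ar}$, the algebra $\operatorname{gr}_FA$ has dimension $\dim A$, and $e(A)\geq e(\operatorname{gr}_FA)$.

Call *column* one of the vectors $(u_{jk})_j$ or $(v_{jj'l})_j$. As $J\subset F^{a+1}$, the following equations hold in $\operatorname{gr}_FA$:

- (E1) the relations among the $u$'s and $v$'s that hold identically in $b,c,g$;
- (E2) $\sum_j(d_{ij}+w_{ij}d_0)\beta_j=0$, for every column $\beta$ and $i\leq h-2n$;
- (E3) $\sum_kd'_{ik}u_{jk}=0$.

For (E3), the left side has weight $2a+1$ and the error term lies in $F^{2a+2}$.

These equations are generated by ones that are homogeneous in each of the three families. Extend scalars to $\bar L$. Pass to the initial ideal for the degree in the $d$'s, and then for the degree in the $u$'s. This preserves the Hilbert function and the equations.

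Choose an irreducible component $Z$ of maximal dimension of the resulting scheme. It is stable under the three scalings, and
$$\dim Z>s,\qquad e(\mathcal O(Z))\leq e(A).$$

*Second step: projection.* Since $\dim Z>s$, some column $\beta$ has an entry $\beta_{j_0}$ that is non-zero on $Z$. Let $Z_1$ be the closure of the image of $Z$ under $(d_0,(d_{ij}),\beta)$.

By (E1), the function field of $Z$ is generated over that of $Z_1$ by the $d'_{ik}$, the $u_{j_0k}$ and the two $v_{j_0j_0l}$. Either all the $u_{j_0k}$ vanish, or (E3) eliminates $h'-n$ of the $d'_{ik}$. In both cases the transcendence degree is at most $(h'-n)h'+n+2$. Hence
$$\dim Z_1\geq\tbinom h2-n.$$

A transcendence basis chosen among these generators gives a polynomial algebra over $\mathcal O(Z_1)$ inside $\mathcal O(Z)$. Therefore
$$e(\mathcal O(Z))\geq\Bigl(\frac a{a+1}\Bigr)^{h'}3^{-2}\,e(\mathcal O(Z_1))\geq\frac{e(\mathcal O(Z_1))}{27}.$$

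As $\dim Z_1>h$, the variety $Z_1$ is the bicone over some $Y\subset\mathbb P^{\binom h2}\times\mathbb P^{h-1}$. The weight of $\beta$ is at most $3a$. Summing the bigraded Hilbert polynomial of $Y$ gives
$$e(\mathcal O(Z_1))\geq\sum_j3^{-j-1}\bigl(H^{\dim Y-j}\eta^j\cdot Y\bigr)=3^{-h}m_Y(3).$$

*Third step: cutting.* Impose $d_0=0$, and then the $2n$ missing equations $\sum_jd_{ij}\beta_j=0$, keeping one irreducible component each time. The first intersection is non-empty because $\dim Y>h-1$. The others are non-empty because $H+\eta$ is ample.

Each operation lowers the dimension by at most $1$ and multiplies $m_Y(3)$ by at most $4$. We reach a subvariety of $\mathcal N$ of codimension at most $3n+2$, and Lemma 1.1.1 concludes. $\square$

## 2. Cup products and auxiliary primes

### 2.1. The setting

From now on, $V$ is as in the Theorem. By Linnik's theorem there is a prime $\ell_0\equiv-1\pmod{8Np}$ with $\ell_0\leq(Np)^{O(1)}$. Put $E=\mathbb Q(\sqrt{-\ell_0})$. All primes dividing $2Np$ split in $E$; write $p=v\bar v$. Let $S$ be the set of primes dividing $Np\ell_0$, let $G_S=G_{\mathbb Q,S}$, and let $c$ be a complex conjugation.

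The field $E$ is ramified at $\ell_0$ and $V$ is not, so (H2) also holds over $E$. Fix $\sigma_0\in G_{E(\mu_{p^\infty})}$ with distinct eigenvalues on $\bar V$. None of them is $1$, because $\sigma_0$ is symplectic. Fix one of them, $\alpha$, and let $e\in\operatorname{End}V$ be the projector on the corresponding eigenline of $\sigma_0$.

Write $W=\operatorname{Ind}_E^{\mathbb Q}V=V\oplus V$, with $c(v_1,v_2)=(cv_2,cv_1)$. It carries the symplectic form
$$\langle v_1,v_2'\rangle+\langle v_2,v_1'\rangle.$$
The exchange $\iota$ of the two factors commutes with $G_{\mathbb Q}$.

Let $\dagger$ denote adjunction on $V$, and let $X\in\operatorname{End}V$ act on $W$ by $(X,-X^\dagger)$. This identifies $\operatorname{End}V$ with a $G_{\mathbb Q}$-submodule $\mathfrak g\subset\mathfrak{sp}(W)$. It is the adjoint module governing conjugate self-dual deformations of $V|_{G_E}$.

Put
$$\mathbf H=H^1(G_S,W),\qquad\mathbf H'=H^1(G_S,W(-1)),$$
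of dimensions $h$ and $h'$. Let $\mathbf K\subset\mathbf H$ and $\mathbf K'\subset H^1(G_S,W(1))$ be the subspaces of classes that are locally trivial at $S$. Since $\dim H^1_f(\mathbb Q,V)\leq h$, it suffices to bound $h$.

**Lemma 2.1.1.**

1. *We have $\dim\mathbf K\geq h-2n$ and $\dim\mathbf K'=h'-n$.*
2. *We have $H^1(\mathbb Q_\ell,\mathfrak g)=H^1_f(\mathbb Q_\ell,\mathfrak g)$ for $\ell\neq p$, and $H^1_f(\mathbb Q,\mathfrak g)=0$.*

*Proof —* By purity at all primes [Ca], the local invariants of $W$, $W(1)$ and $\mathfrak g(1)$ vanish. Local duality and the local Euler characteristic formula then give $H^1(\mathbb Q_\ell,W)=0$ for $\ell\neq p$, and $\dim H^1(\mathbb Q_p,W)=2n$. They also give the first part of (2).

By Poitou–Tate duality, $\mathbf K'$ is dual to $H^2(G_S,W(-1))$. This has dimension $h'-n$ by the global Euler characteristic formula.

The last assertion is Thorne's theorem [Th]: for a regular algebraic polarizable cuspidal representation over a CM field $E$, the polarized adjoint Selmer group vanishes if the Galois representation is irreducible over $E(\mu_{p^\infty})$. $\square$

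### 2.2. The pairings attached to a Galois element

Put $\mu(w,w')(X)=\langle Xw,w'\rangle$. This defines equivariant maps to $\mathfrak g^*(1)$ from $W\otimes W$ and from $W(-1)\otimes W(1)$. The first is symmetric.

Fix cocycles representing bases of $\mathbf H$, $\mathbf H'$ and $\mathbf K'$, the basis of $\mathbf H$ beginning with one of $\mathbf K$. Let $(x,y)$ be a pair of basis cocycles in $\mathbf H\times\mathbf K$ or in $\mathbf H'\times\mathbf K'$. For $\ell\in S$, write $y|_{G_{\mathbb Q_\ell}}=dm_\ell$.

Since $H^1_f(\mathbb Q,\mathfrak g)=0$, the Poitou–Tate sequence gives two facts:

- $H^2(G_S,\mathfrak g^*(1))$ injects into the sum of the local $H^2$;
- $H^1(G_S,\mathfrak g^*(1))$ surjects onto $\bigoplus_{\ell\in S}H^1/H^1_f$.

We can therefore choose a continuous $1$-cochain $\zeta=\zeta_{x,y}$ with
$$d\zeta=\mu(x\cup y),\qquad[\zeta+\mu(x\cup m_\ell)]\in H^1_f(\mathbb Q_\ell,\mathfrak g^*(1))\quad(\ell\in S).\tag{1}$$

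Let $G'\subset G_S$ be the kernel of the action on $W$. For $\sigma\in G'\sigma_0$, put $m_\sigma=(\sigma-1)^{-1}y(\sigma)$ and
$$\omega_\sigma(x,y)=\bigl(\zeta+\mu(x\cup m_\sigma)\bigr)(\sigma)(e).$$
Extend $\omega_\sigma$ bilinearly. We fix a basis of $\mathbb Z_p(1)$, so its values lie in $L$.

**Lemma 2.2.1.** *There are commutators $\gamma_1,\dots,\gamma_{s-1}$ in $G'$, with $s$ as in §1.2, and a basis $(\beta_k)$ of $\Lambda^2\mathbf H^*\oplus(\mathbf H'\otimes\mathbf K')^*$, such that*
$$\omega_{\gamma_k\sigma_0}-\omega_{\sigma_0}=\beta_k$$
*on $\mathbf H\times\mathbf K$ and on $\mathbf H'\times\mathbf K'$.*

*Proof —* Let $g,g'\in G'$ and $\gamma=[g,g']$. The cocycles $x$ and $y$ vanish on $\gamma$. By (1),
$$(\omega_{\gamma\sigma_0}-\omega_{\sigma_0})(x,y)=\zeta(\gamma)(e)=\langle e\,x(g'),y(g)\rangle-\langle e\,x(g),y(g')\rangle.\tag{2}$$
The right side makes sense on $\mathbf H\times\mathbf H$, where it is alternating. We must show that these forms span the space in the statement.

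Evaluation followed by the first projection $W\to V$ gives a homomorphism
$$G'\longrightarrow\operatorname{Hom}(\mathbf H,V)\oplus\operatorname{Hom}(\mathbf H',V(-1))\oplus\operatorname{Hom}(\mathbf K',V(1)).$$
We claim that its image spans the target. The Lie algebra of $G_S/G'$ is reductive. It acts semisimply on the three modules, and without invariants since their weights are non-zero. So their $H^1$ for $G_S/G'$ vanishes, and restriction to $G'$ is injective. The three modules are absolutely irreducible and pairwise non-isomorphic over $E$, which proves the claim.

By bilinearity we may thus replace $g$ and $g'$ in (2) by arbitrary vectors of the target. Choose $v_0\in eV$ and $v_0'\in e^\dagger V$ with $\langle v_0,v_0'\rangle=1$. Then $ev_0'=e^\dagger v_0=0$. Take the vectors $u\otimes v_0$ and $u'\otimes v_0'$.

- For $u,u'\in\mathbf H^*$, we get the form $u(y)u'(\iota x)-u(x)u'(\iota y)$ on $\mathbf H\times\mathbf H$, and $0$ on $\mathbf H'\times\mathbf K'$.
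- For $u\in\mathbf H'^*$ and $u'\in\mathbf K'^*$, we get $0$ on $\mathbf H\times\mathbf H$, and $-u(x)u'(\iota y)$ on $\mathbf H'\times\mathbf K'$.

These forms span. $\square$

We put $\sigma_k=\gamma_k\sigma_0$ for $k\geq1$, and $\omega_k=\omega_{\sigma_k}$ for $0\leq k<s$.

### 2.3. The limit group

For each $\nu\geq1$, choose a set $Q_\nu=\{q_{0,\nu},\dots,q_{s-1,\nu}\}$ of primes outside $S$, split in $E$ and congruent to $1$ modulo $p^\nu$. By Chebotarev we may arrange that chosen Frobenius elements at $q_{k,\nu}$ act on $\bar V^{\rm ss}$ as $\sigma_0$, and tend to $\sigma_k$ in $G_S$.

Let $G_\nu$ be the Galois group over $\mathbb Q$ of the maximal pro-$p$ extension of $E(\bar V^{\rm ss},\mu_p)$ unramified outside $S\cup Q_\nu$. Define $G_0$ in the same way with $Q_0=\emptyset$. The group $G_0$ is topologically finitely generated, and all the cochains of §2.2 factor through it.

By a Frattini argument, $G_\nu$ is generated by lifts of fixed generators of $G_0$ and by inertia generators at $Q_\nu$. So there are a free profinite group $\mathfrak F$ of finite rank and surjections $\mathfrak F\to G_\nu$ which send its generators to:

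- the lifts just mentioned;
- for generators named $\tau_k$, the tame inertia generator at $q_{k,\nu}$ given by our basis of $\mathbb Z_p(1)$;
- for generators named $\phi_k$, a Frobenius element at $q_{k,\nu}$.

Fix a non-principal ultrafilter, to which "almost all $\nu$" will refer. Let $\Gamma^+$ be the limit of the finite quotients of $\mathfrak F$ that factor through $G_\nu$ for almost all $\nu$. The following properties are checked on finite quotients.

- There is a surjection $\Gamma^+\to G_0$ sending $\phi_k$ to $\sigma_k$. Its kernel is normally generated by the $\tau_k$.
- The elements $\tau_k$ and $\phi_k$ commute.
- For $\ell\in S$, the maps $G_{\mathbb Q_\ell}\to G_\nu$ induce a continuous map $G_{\mathbb Q_\ell}\to\Gamma^+$, since $G_{\mathbb Q_\ell}$ is finitely generated.

Let $\Gamma\subset\Gamma^+$ be the subgroup of index $2$ corresponding to $E$.

**Proposition 2.3.1.** *Let $(x_j)$ be the basis of $\mathbf H$. Let $\Xi_j\in H^1(\Gamma^+,\mathfrak g)$ be classes lying in $H^1_f$ at each $\ell\in S$, with $\Xi_j(\tau_k)=\lambda_{kj}e$. If $\sum_j\Xi_j\cup x_j=0$ in $H^2(\Gamma^+,W)$, then*
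$$\sum_{k,j}\lambda_{kj}\,\omega_k(x_j,y)=0\qquad(y\in\mathbf K).$$
*The same holds with $\mathbf H'$, $W(-1)$, $\mathbf K'$ in place of $\mathbf H$, $W$, $\mathbf K$.*

*Proof —* Every continuous $2$-cocycle $f$ of $\Gamma^+$ with values in $L(1)$ satisfies
$$\sum_{\ell\in S}\operatorname{inv}_\ell(f)=\pm\sum_k\bigl(f(\tau_k,\phi_k)-f(\phi_k,\tau_k)\bigr),\tag{3}$$
with a universal sign. Indeed, we may scale $f$ to be integral. Modulo any power of $p$ it then comes from $G_\nu$ for almost all $\nu$, and (3) is the reciprocity law for the Brauer group of $\mathbb Q$.

Write $\sum\Xi_j\cup x_j=d\xi$, and let $y$ be a basis cocycle. By (1),
$$f=\xi\cup y+\sum_j\Xi_j\cup\zeta_{x_j,y}$$
is a cocycle. On a subgroup where $y=dm$, it is cohomologous to
$$\sum_j\Xi_j\cup\bigl(\zeta_{x_j,y}+\mu(x_j\cup m)\bigr).$$

At $\ell\in S$ both factors lie in $H^1_f$, so the invariant is zero. On $\langle\tau_k,\phi_k\rangle$, take $m=m_{\sigma_k}$. The second factor vanishes on $\tau_k$, so the $k$-th term on the right of (3) is $\sum_j\lambda_{kj}\omega_k(x_j,y)$. $\square$

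## 3. A patched eigenvariety

### 3.1. Automorphic forms

Put $m=n+2$, which is divisible by $4$. Let $\mathrm U(m)$ be the definite unitary group of [BC, §6.2] attached to $E$. It is quasi-split at all finite places. We need forms of the two statements called Rep and AC in [BC], both of which are now available.

*Galois representations.* Let $\Pi$ be an automorphic representation of $\mathrm U(m)$ of regular weight $\lambda_1>\dots>\lambda_m$. There is a semisimple $r_\Pi:G_E\to\mathrm{GL}_m(\bar{\mathbb Q}_p)$ with the following properties.

- It satisfies $r_\Pi^{c}\simeq r_\Pi^*(1)$.
- At a split place, including $v$, the representation $\Pi$ is tempered, and $r_\Pi$ corresponds to $\Pi|\det|^{1/2}$ up to Frobenius semisimplification.
- At $v$ it is de Rham, with Hodge–Tate weights $\kappa_i=-\lambda_i+i-1-m/2$.
- It is unramified at a non-split place where $\Pi$ has a vector fixed by a special maximal compact subgroup.

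This follows from the endoscopic classification for generic parameters ([Mo], [KMSW], completed by [AGIKMS] and [HD]), together with [CH] and [Ca].

*The non-tempered representation.* Let $\lambda^0$ be the weight with infinitesimal character $\{\pm a_i,\pm\frac12\}$.

**Lemma 3.1.1.** *There is an automorphic representation $\Theta$ of $\mathrm U(m)$ of weight $\lambda^0$ with the following local components. At split $\ell$ it is the induced representation $\pi_\ell\times1_{\mathrm{GL}_2}$. At inert $\ell$ it is unramified. At $\ell_0$ it has a vector fixed by a special maximal compact subgroup.*

*Proof —* The base change $\pi_E$ is cuspidal and conjugate symplectic. By [Mo], every member of the corresponding packet of the quasi-split group $\mathrm U(n/2,n/2)$ is automorphic. Choose a member that is unramified at inert places and, at infinity, is the discrete series paired with $\lambda^0$ in the Weil representation [KV]. It is cuspidal, being discrete and tempered.

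Consider its theta lift to $\mathrm U(m)$, with trivial splitting characters. The local lifts are non-zero and have the required form. At split places this is [Mi], and at inert places it is the unramified correspondence. At $\ell_0$, the lift of an unramified unitary principal series $\sigma$ is the Langlands quotient of $|\cdot|_E^{1/2}\rtimes\sigma$, by [AG, §4]. This quotient is spherical.

The local doubling integrals are non-zero, by [GQT, §11] at finite places and by Schur orthogonality at infinity. Since $L(3/2,\pi_E)\neq0$, the Rallis inner product formula [GQT] shows that the global lift is non-zero. $\square$

The Galois representation of $\Theta$ is $1\oplus V\oplus\chi$. By [BC, Lemma 8.2.1], its refinement
$$(1,\varphi_1,\dots,\varphi_n,p^{-1})\tag{4}$$
is accessible, where $(\varphi_i)$ is given by (H1).

Choose a tame level $K^p$ as follows. At $\ell\mid N$, take the mirabolic congruence subgroup of level the conductor of $\pi_\ell$. At the other primes, take a hyperspecial subgroup (special at $\ell_0$) fixing a vector of $\Theta_\ell$. Then $\Theta^{K^p}\neq0$.

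Let $\mathrm{Iw}\supset\mathrm{Iw}_1$ be the Iwahori and pro-$p$ Iwahori subgroups at $p$. As $p-1>m$, the group $\mathrm U(m)(\mathbb Q)$ has no element of order $p$, so the stabilizers at level $K^p\mathrm{Iw}_1$ are trivial. The mass formula [GHY] then gives
$$h_0:=\#\,\mathrm U(m)(\mathbb Q)\backslash\mathrm U(m)(\mathbb A_f)/K^p\mathrm{Iw}_1\leq(Np)^{O(1)}.\tag{5}$$

### 3.2. Patching

At $q\in Q_\nu$, use the parahoric subgroup of type $(m-1,1)$, and its subgroup of index $p^\nu$ defined by the last diagonal entry. The diamond operators form a group $\Delta_\nu\simeq(\mathbb Z/p^\nu)^s$.

Let $P_\nu$ be the completed homology in degree $0$ at this level, with infinite level at $p$. We localize it at the maximal ideal of $\Theta$ and, for each $q$, at the residual eigenvalue $\alpha$ of the normalized operator $U_q$ of $\operatorname{diag}(1,\dots,1,q)$. It is projective over $\mathcal O[\Delta_\nu][[\mathrm{Iw}]]$.

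The local theory is that of [CHT, §3.1]. We have $q\equiv1\pmod p$, and $\alpha$ is a simple Frobenius eigenvalue on $1\oplus\bar V\oplus\bar\chi$. Hence a representation contributing to the localization has the form $\Pi'\times\psi$, where $\Pi'$ is unramified and $\psi$ is a tame character lifting $\alpha$, not linked to $\Pi'$. It contributes one line, on which the diamond operators act by $\psi$. The representation $\Theta_q$ has this form, with $\psi$ unramified.

Counting forms with trivial diamond action in one regular weight shows that the rank of $P_\nu$ over $\mathcal O[\Delta_\nu][[\mathrm{Iw}_1]]$ is at most $h_0$.

Forms of regular weight are dense in the dual of $P_\nu$. So the traces of the $r_\Pi$ glue to a pseudocharacter $T_\nu$ with values in the Hecke algebra of $P_\nu$.

Put $\Lambda=\mathcal O[[\delta_0,\dots,\delta_{s-1}]]$, where $1+\delta_k$ maps to the diamond operator corresponding to $\tau_k$. Ultrapatching ([Sc, §9], [GN]) gives a projective $\Lambda[[\mathrm{Iw}]]$-module $P$ with at most $h_0$ generators, and an action of $\mathrm{GL}_m(\mathbb Q_p)$ on it. For an open ideal $\mathfrak a\subset\Lambda$ and an open subgroup $K_p\subset\mathrm{Iw}$, there are isomorphisms
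$$(P/\mathfrak a)_{K_p}\simeq(P_\nu/\mathfrak a)_{K_p}\quad\text{for almost all }\nu,\tag{6}$$
compatible with any given finite set of Hecke operators. This construction uses only the bound on the ranks.

A finitely generated profinite group has finitely many pseudocharacters with a given reduction and values in a given finite ring [Ch2]. Hence the $T_\nu$ converge to a continuous pseudocharacter $T$ of $\Gamma$, with values in a commutative algebra of endomorphisms of $P$.

We need two kinds of elements of $\mathcal O[\Gamma]$.

- Let $e_k$ be the $\alpha$-isotypic projector for the prime-to-$p$ part of $\phi_k$.
- For $w\mid N\ell_0$, let $\theta_w=1-\tau_w\varepsilon_w$. Here $\tau_w$ lifts a generator of the $\mathbb Z_p$-quotient of the inertia group $I_w$, and $\varepsilon_w$ averages over the finite image of the kernel of that quotient.

In any representation, the kernel of $\theta_w$ is the space of $I_w$-invariants. Let $j_w$ be the rank of $\theta_w$ on $V$.

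**Lemma 3.2.1.** *The pseudocharacter $T$ has the following properties.*

1. *It is invariant under the anti-involution $g\mapsto\chi(g)cg^{-1}c^{-1}$.*
2. *We have $\tau_k-1-\delta_ke_k\in\ker T$.*
3. *For all $\gamma_i\in\Gamma$, the antisymmetrized trace $S_{j_w+1}(T)(\theta_w\gamma_1,\dots,\theta_w\gamma_{j_w+1})$ of [BC, §1.2.1] vanishes.*

*Proof —* By (6) and density, it suffices to check these identities for the $r_\Pi$ of regular weight. The first is conjugate self-duality, and the second is the local description at $Q_\nu$.

For the third, the choice of $K^p$ gives $\operatorname{cond}_wr_\Pi\leq\operatorname{cond}_wV$. The two Swan conductors are equal, because they can be read on the residual representations. So $\theta_w$ has rank at most $j_w$ on $r_\Pi$. $\square$

### 3.3. The family and its degree

Consider the line of weights $\lambda^0+t(m-1,\dots,1,0)$. Let $\mathcal V$ be a small closed polydisc around $0$ in the coordinates $(t,\delta_0,\dots,\delta_{s-1})$, and let $\mathcal C$ be the analytic principal series of $\mathrm{Iw}$ over $\mathcal V$ [BC, §7.3.3].

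We apply the construction of [BC, §7.3] to the Banach module $\operatorname{Hom}_{\Lambda[[\mathrm{Iw}]]}(P,\mathcal C)$. It is a direct summand of $\mathcal C^{h_0}$. The operator $U$ of $u_p=\operatorname{diag}(p^{m-1},\dots,p,1)$ is compact on it.

For each $\nu$, the refined representation $(\Theta,(4))$ gives a primitive integral eigenvector with trivial diamond action. By (6), their limit is a non-zero eigenvector in the fibre at $0$.

After shrinking $\mathcal V$, Riesz theory gives a finite free Hecke-stable summand whose fibre at $0$ is the generalized $U$-eigenspace containing this vector. Let $D$ be its rank.

Let $X$ be the reduced spectrum of the $\mathcal O(\mathcal V)$-algebra generated on this summand by the $T(\gamma)$ and the Atkin–Lehner operators $F_1,\dots,F_m$. Then $X\to\mathcal V$ is finite and torsion free, of generic degree at most $D$. The eigenvector defines a point $z\in X$. Its local ring $A=\mathcal O_{X,z}$ satisfies
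$$\dim A=s+1,\qquad e(A)\leq D.\tag{7}$$

**Lemma 3.3.1.** *We have $D\leq(a_1Np)^{O(1)}$.*

*Proof —* This is the usual slope count. The slope $\varsigma$ of $U$ at $z$ is $O(a_1)$. Put $r=\lceil2\varsigma\rceil+1$.

The unit ball of the fibre of $\mathcal C$ at $0$ is an integral Tate algebra in $\binom m2$ variables. The element $u_p$ multiplies each variable by a positive power of $p$. So its image modulo $p^r$ has at most $r^{\binom m2}$ generators.

The operator $U$ is a sum of $p^{O(1)}$ translates of $u_p$. Evaluating on generators of $P$, we see that the image of $U$ modulo $p^r$ has at most $D_0=h_0\,p^{O(1)}r^{\binom m2}$ generators.

On the saturated lattice of the generalized eigenspace, $\det U$ has valuation $D\varsigma$. Hence $D\varsigma\geq r(D-D_0)$, so $D\leq2D_0$. We conclude by (5). $\square$

Note that this bound does not depend on the number $s$ of auxiliary primes.

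### 3.4. Refinements

Shrink $\mathcal V$ so that the valuations of the $F_i$ are locally constant on $X$. Let $Z\subset X$ consist of $z$ and of all points whose coordinate $t$ is a sufficiently large integer divisible by $p-1$, with $\delta$ arbitrary.

Since $X\to\mathcal V$ is finite and torsion free, the points of $Z$ with $t$ above any given bound are Zariski dense and accumulate at every point of $Z$. For $y\in X$, let $\rho_y$ be the semisimple representation of $\Gamma$ with trace $T_y$.

**Lemma 3.4.1.** *For $y\in Z$, the representation $\rho_y$ is crystalline at $v$, with weights $\kappa_i(y)$ and Frobenius eigenvalues $p^{\kappa_i(y)}F_i(y)$.*

*Proof —* This is clear for $z$. Let $y\neq z$ have weight $\lambda$. The control theorem [Ch1, Prop. 4.7.4] rests on an estimate for $u_p$ acting on the coefficient module, so it applies to $P$. Thus $y$ occurs in the patched module of classical forms of weight $\lambda$, which is finite free over $\Lambda$. By (6), modulo any power of $p$, the pseudocharacter $T_y$ factors through the classical Hecke algebra $\mathbb T_\nu(\lambda)$ for almost all $\nu$.

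*Semistability.* The algebra $\mathbb T_\nu(\lambda)[G_E]/\ker T_\nu$ is a lattice in a sum of representations $r_\Pi$. These are semistable at $v$, with weights independent of $\nu$. The trace form on the semisimple algebra generated by $\rho_y(\Gamma)$ is non-degenerate. So each finite quotient of the order generated by $\rho_y(\Gamma)$ is a quotient of a finite sum of such lattices.

Liu's theorem [Li] states that a lattice is semistable if all its finite quotients are subquotients of semistable lattices with uniformly bounded weights. Hence $\rho_y$ is semistable at $v$.

*Weights and eigenvalues.* Let $R_v$ be the local pseudodeformation ring. By [WE], it has a reduced flat quotient whose $\bar{\mathbb Q}_p$-points are the traces of the semistable representations with weights $\kappa_i(y)$. Let $\tilde R$ be the normalization of this quotient.

The coefficients of the characteristic polynomial of Frobenius are bounded functions on the generic fibre of $\tilde R$. They are also analytic. Indeed, by [BC, Lemma 7.8.11] there is locally a proper surjective cover carrying a generically semisimple family of representations. They are analytic on that cover by [BeCo], and they descend by normality.

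By [dJ, Thm. 7.4.1] these functions lie in $\tilde R[1/p]$. As $\tilde R$ is finite over $R_v$, their graph is Zariski closed in $\mathbb A^m$ over $R_v[1/p]$.

The symmetric functions of the $p^{\kappa_i}F_i$ are central in the Iwahori–Hecke algebra. Together with $T_\nu$, they satisfy the equations of this graph on the classical forms of weight $\lambda$. The denominators in these equations do not depend on $\nu$. By (6), the equations hold at $y$. This gives the weights and the eigenvalues.

Finally, the slopes differ by more than $1$ when $t$ is large, so the monodromy operator is zero. $\square$

Together with [BC, Lemma 7.5.12], this shows that each $\Lambda^jT$ is a weakly refined family at $v$ in the sense of [BC, §4.2.3]. Its first weight is $\kappa_1+\dots+\kappa_j$ and its eigenvalue function is $F_1\cdots F_j$. By Lemma 3.2.1(1), $T$ is also weakly refined at $\bar v$, with data $(-\kappa_m-1,F_m^{-1})$. We may therefore use [BC, §§3–4], which are written for an arbitrary topological group receiving $G_{\mathbb Q_p}$.

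## 4. The Arthur point and the proof of the theorem

### 4.1. The generalized matrix algebra

Let $\mathfrak m$ be the maximal ideal of $A$, let $K$ be its total fraction ring, and put $\mathfrak d=(\delta_0,\dots,\delta_{s-1})$.

By [BC, Thm. 1.4.4], the algebra $R=A[\Gamma]/\ker T$ embeds in $M_m(K)$ as a generalized matrix algebra. Its blocks are indexed by $1,V,\chi$, and their entries lie in fractional ideals $A_{i,j}$. Put $B=A_{V,1}$ and $C=A_{1,V}$. Let $I$ be the total reducibility ideal. Modulo an ideal containing $I$, the diagonal blocks are representations $\rho_1,\rho_V,\rho_\chi$.

For $\{i,j,k\}=\{1,V,\chi\}$, the dual of $A_{i,j}/(A_{i,k}A_{k,j}+\mathfrak mA_{i,j})$ embeds in the space of continuous extensions of $j$ by $i$ [BC, Thm. 1.5.5, Prop. 1.5.10]. By Lemma 3.2.1(1) and (2), both $\tau_k$ and $c\tau_kc^{-1}$ are trivial in $R/\mathfrak dR$. So these are extensions of representations of $G_{E,S}$.

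Finally, the symmetry gives an isomorphism $A_{\chi,V}\simeq B$ and an equality $A_{\chi,V}A_{V,\chi}=BC$ [BC, Lemma 1.8.5].

**Lemma 4.1.1.** *We have $A_{\chi,1}=A_{\chi,V}B$, $\ I=BC$ and $t\in I$.*

*Proof —* Consider an extension of $1$ by $\chi$ arising as above. It is crystalline at $v$ and $\bar v$, by [BC, Thm. 4.3.6] applied to the two weak refinements of $T$.

Let $w\mid N\ell_0$. The $V$-block of $\theta_w$ has a minor of size $j_w$ that is a unit. Border it with the row $\chi$ and the column $1$. By Lemma 3.2.1(3), applied to matrix units and an element of $A_{1,\chi}$, the bordered minor is killed by $A_{1,\chi}$. So it vanishes, as $T$ is faithful on $R$. Expanding it shows that the $(\chi,1)$ entry of $\theta_w$ lies in $A_{\chi,V}B$. Hence the extension is unramified at $w$.

The extension thus lies in $H^1_f(E,L(1))=\mathcal O_E^\times\otimes L=0$. Nakayama's lemma gives the first equality. The second follows from it and from
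$$I=BC+A_{\chi,V}A_{V,\chi}+A_{1,\chi}A_{\chi,1}.$$

By [BC, Thm. 4.3.4], the difference $\kappa_{m/2+1}-\kappa_1$ is constant modulo $I$. It equals a constant plus $mt/2$, so $t\in I$. $\square$

Since $t$ is not a zero divisor, all the $A_{i,j}$ span $K$. In particular, $A_{\chi,V}=\vartheta B$ for some $\vartheta\in K^\times$.

### 4.2. The reducibility locus

The exterior powers of $T$ are not residually multiplicity free, so we cannot quote [BC, Thm. 4.4.4]. We adapt its proof.

**Lemma 4.2.1.** *Let $J\supset I$ be a proper ideal of finite colength. Over $A/J$, the character $\rho_1$ is trivial, and $F_1$ and $F_m$ are constant. The representation $\rho_V$ is crystalline at $v$, with Frobenius eigenvalues $p^{\kappa_i(z)}F_i$ for $1<i<m$.*

*Proof —* All weights are constant over $A/J$, because $t\in I$. By [BC, Thm. 4.3.2], $\rho_1$ is crystalline at $v$ and $\bar v$. Its Frobenius eigenvalues there are constant multiples of $F_1$ and $F_m^{-1}$.

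The projector $e_k$ vanishes on $\rho_1$ and $\rho_\chi$. So $\rho_1$ kills $\tau_k$ and, by symmetry, $c\tau_kc^{-1}$. It is therefore an everywhere unramified character of $G_E$ with values in a torsion-free group. Hence it is trivial, and $F_1$ and $F_m$ are constant.

Fix $2\leq j\leq n+1$. Let $M_1,M_V\subset K^m$ be the column modules of $R$. Let $M\subset\Lambda^jK^m$ be the $A$-module spanned by the wedge products of one vector of $M_1$ and $j-1$ vectors of $M_V$. It is stable under $R^\times$ and spans $\Lambda^jK^m$.

The component of $M$ with one coordinate in the block $1$ and $j-1$ in the block $V$ is exactly $\Lambda^{j-1}A^n$. Indeed, the terms that do not use the coordinate $1$ of the vector of $M_1$ have coefficients in $BC=I$. Projection on this component gives an equivariant surjection
$$M/JM\longrightarrow\rho_1\otimes\Lambda^{j-1}\rho_V.\tag{8}$$

The group $R^\times$ acts on the semisimplification of $M/\mathfrak mM$ through its block diagonal quotient. We can read this action on the subgroup of constant block diagonal matrices. It contains $\Lambda^{j-1}V$ once, and its other pieces are copies of
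$$\Lambda^jV,\qquad(\Lambda^{j-2}V)(1),\qquad(\Lambda^{j-1}V)(1).$$
The kernel of (8) is built from these other pieces.

The eigenvalue $\varphi_1\cdots\varphi_{j-1}$ occurs in none of the other pieces, by purity. It occurs once in $\Lambda^{j-1}V$, by (H1).

Spread $M$ out to a torsion-free sheaf near $z$, as in [BC, Lemma 4.3.7]. At the points of $Z$ in a dense open set, its fibres are the $\Lambda^j\rho_y$. So [BC, Thm. 3.4.1] applies, and
$$D^+_{\rm crys}\bigl((M/JM)(\kappa_1+\dots+\kappa_j)\bigr)^{\varphi=F_1\cdots F_j}$$
has the same length as $A/J$.

This functor vanishes on the kernel of (8). As at the end of the proof of [BC, Thm. 4.3.2], its value on $\Lambda^{j-1}\rho_V$ is then free of rank one over $A/J$.

By [BC, Thm. 2.5.6], $\rho_V$ is a trianguline deformation of the non-critical refinement in (H1), with constant weights. By [BC, Thm. 2.5.1] it is crystalline. The periods just found give its eigenvalues. $\square$

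**Corollary 4.2.2.** *We have $\mathfrak m=I+\mathfrak d$.*

*Proof —* Take $J=I+\mathfrak d+\mathfrak m^2$. Then $\rho_V$ is a first-order conjugate self-dual deformation of $V$ as a representation of $G_{E,S}$, and it is crystalline above $p$. By Lemma 2.1.1(2) it is trivial.

So $T$ and the $F_i$ are constant modulo $J$, as are $t$ and the $\delta_k$. These functions generate $\mathcal O(X)$ topologically. Hence $J=\mathfrak m$, and we conclude by Nakayama's lemma. $\square$

### 4.3. The relations

Now put $J=I+\mathfrak d^2=I+\mathfrak m^2$. Over $A/J$, write $\rho_V$ as $1+\Xi$ times the constant deformation. By symmetry, $\Xi$ defines a class in $H^1(\Gamma^+,\mathfrak g)\otimes\mathfrak m/J$. It lies in $H^1_f$ at $S$, by Lemmas 2.1.1 and 4.2.1. By Lemma 3.2.1(2), it satisfies $\Xi(\tau_k)=\delta_ke$.

*The module $B$.* By Lemma 4.1.1, $A_{V,\chi}A_{\chi,1}\subset IB$. So the $(V,1)$ block of $R$ is a cocycle of $\Gamma$ with values in $\rho_V\otimes B/JB$.

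Use Shapiro's lemma to view the basis $(x_j)$ of $\mathbf H$ as a basis of $H^1(G_{E,S},V)$. Modulo $\mathfrak m$, the class of our cocycle is $\sum_jx_j\otimes b_j$ for some $b_j\in B$. By §4.1, the $b_j$ generate $B$.

This class lifts to $\rho_V\otimes B/JB$, so the connecting homomorphism kills it:
$$\sum_j(\Xi\,b_j)\cup x_j=0\quad\text{in }H^2(\Gamma^+,W)\otimes\mathfrak mB/JB.$$
Apply an arbitrary linear form on $\mathfrak mB/JB$, and then Proposition 2.3.1. We obtain
$$\sum_j\Bigl(\sum_k\delta_k\,\omega_k(x_j,y)\Bigr)b_j\in JB\qquad(y\in\mathbf K).\tag{9}$$

*The module $C$.* By Soulé's theorem, $\dim H^1(G_{E,S},L(-1))\leq2$ (see [BC, Prop. 5.2.3]). So $A_{1,\chi}/A_{1,V}A_{V,\chi}$ has two generators. Let $g_1,g_2$ be their products with $\vartheta$. Then $g_1B+g_2B\subset C$, and
$$A_{1,\chi}A_{\chi,V}\subset g_1B+g_2B+IC.$$

The $(1,V)$ block therefore gives a cocycle with values in $\rho_V^*\otimes C/(JC+g_1B+g_2B)$. Let $(x'_j)$ be the basis of $\mathbf H'=H^1(G_{E,S},V^*)$. The same argument gives $c_1,\dots,c_{h'}$ with $C=\sum Ac_j+g_1B+g_2B$ and
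$$\sum_j\Bigl(\sum_k\delta_k\,\omega_k(x'_j,y)\Bigr)c_j\in JC+g_1B+g_2B\qquad(y\in\mathbf K').\tag{10}$$

### 4.4. End of the proof

*Proof of the Theorem —* Let $(y'_i)$ be the basis of $\mathbf K'$, and put
$$d_0=\sum_{k\geq0}\delta_k,\qquad d_{ij}=\sum_{k\geq1}\delta_k\beta_k(x_j,x_i),\qquad d'_{ij}=\sum_{k\geq0}\delta_k\omega_k(x'_j,y'_i).$$
By Lemma 2.2.1, this is an invertible linear change of the $s$ variables $\delta_k$.

Hypothesis (1) of Proposition 1.2.1 follows from Corollary 4.2.2 and (7), and we have $I=BC$ by Lemma 4.1.1. Hypotheses (2) and (3) are the relations (9) and (10), in view of Lemma 2.1.1(1).

That proposition, together with (7) and Lemma 3.3.1, gives
$$(7/6)^h\ \ll\ e(A)\ \leq\ D\ \leq\ (a_1Np)^{O(1)}.$$
Hence $\dim H^1_f(\mathbb Q,V)\leq h\ll\log(a_1Np)$. $\square$

*Proof of the Corollary —* Here $a_1=(k-1)/2$. The two Frobenius eigenvalues are distinct, and at least one refinement is non-critical. This gives (H1).

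Since $p\nmid N$, the form $f$ has no self-twist by a non-trivial character of $p$-power conductor. So $V$ is absolutely irreducible over $\mathbb Q(\mu_{p^\infty})$.

Finally, $\bar V^{\rm ss}(G_{\mathbb Q(\mu_p)})$ is a non-scalar completely reducible subgroup of $\mathrm{SL}_2$. It therefore contains a non-scalar element of order prime to $p$. This element has distinct eigenvalues and comes from $G_{\mathbb Q(\mu_{p^\infty})}$, which gives (H2). $\square$

### 4.5. Remarks and a question

The proof bounds all of $H^1(G_{E,S},V)$. So the estimate also holds for Selmer groups defined by any other local condition at $p$.

The condition $n\equiv2\pmod4$ makes the sign of $V$ over $E$ equal to $-1$. The condition $a_{n/2}\geq3/2$ makes the infinitesimal character of $\Theta$ regular. Both serve only to produce the Arthur point.

The dependence on $p$ comes from the choice of $E$ and from counting forms of Iwahori level. The Bloch–Kato conjecture predicts that it can be removed.

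**Question.** For a fixed $\pi$, can the multiplicity $e(A)$ be bounded independently of $p$? A positive answer would bound the Selmer ranks of $\pi$ uniformly over the primes considered here.
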